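# Zero-Free Sectors and Scaling of the Fisher Zeros of the Three- and Four-State Potts Models

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

The Potts ferromagnet on the square lattice has a continuous transition for $Q\le4$ and a discontinuous one for $Q>4$ [1,2]. For $Q=2$ the exact solution locates the zeros of the partition function. For $Q=3$ and $4$ no solution is available away from the critical point, and the zeros have mainly been studied by enumeration on small lattices. We prove their scaling law, uniformly in the lattice size, for every real $2<Q\le4$.

With the Hamiltonian
$$\mathcal H=J\sum_{\langle i,j\rangle}\bigl(1-\delta(q_i,q_j)\bigr)\tag{1}$$
and $y=e^{-\beta J}$, the partition function is the polynomial
$$Z_Q(y)=\sum_E\Omega_Q(E)\,y^E,\tag{2}$$
where $\Omega_Q(E)$ counts states of energy $E$. Singularities of the free energy arise where its zeros, the Fisher zeros, accumulate on the real axis [3].

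Suppose the zeros form a curve that meets the axis transversally, with parameter $\theta$. Scaling theory [4,5] then predicts a density
$$g(\theta)\sim\theta^{\kappa},\qquad \kappa=(2-y_T)/y_T,\tag{3}$$
where $y_T$ is the thermal exponent. On an $L\times L$ lattice, the $j$th zero should lie at distance of order $(j/L^2)^{y_T/2}$ from the critical point [6]. Creswick and Kim [7] computed the density of zeros for $Q=3$ and $L=10$ by the microcanonical transfer matrix. They used the self-dual lattice of Chen, Hu and Wu [8], who conjectured that the relevant zeros lie on a circle.

Rigorous results have so far concerned other regimes. Hintermann, Kunz and Wu [9] used a circle theorem to locate the transition for $Q\ge4$. Biskup *et al.* [10] located the zeros at first-order transitions that admit a contour expansion. Closest to the present work, Ott [11] and D'Alimonte and Gassmann [12] obtained analyticity and zero-free neighbourhoods at each fixed noncritical temperature, without determining their size near the critical point. On the real axis, Duminil-Copin and Manolescu [13] proved the scaling relations, and $y_T$ has recently been determined [14,15].

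We show that the zero-free neighbourhood on the torus has the optimal size, a constant times the distance to the critical point. We also determine the distance of the $j$th zero up to constant factors, for all the usual boundary conditions. The main step is an expansion carried out at the scale of the correlation length. It combines Dobrushin's induction on ratios of partition functions [16] with a disagreement coupling in the spirit of [17]. The counting of zeros uses classical tools for entire characteristic functions [18].

## 2 Results

Put
$$u=\frac{y^{-1}-1}{\sqrt Q}=e^z .\tag{4}$$
The critical point is $z=0$, and the self-dual circle $|u|=1$ is the imaginary $z$-axis. Up to a power of $y$, the partition function equals
$$\mathcal Z(z)=\sum_\omega(\sqrt Q\,e^z)^{|\omega|}Q^{k(\omega)},\tag{5}$$
where $\omega$ is a set of open bonds and $k(\omega)$ is its number of clusters [19]. This defines the model for real $Q$. For real $z=t$, the normalized weights form the random-cluster measure $\phi_t$.

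By a *boundary condition* we mean that at most $4L$ extra bonds are added to the $L\times L$ grid, with their ends at boundary sites or at new sites. This includes the free, fixed, cylindrical, periodic and self-dual lattices.

Let $\Lambda_n=\{-n,\dots,n\}^2$. Let $\Delta_t(n)$ be the difference between the wired and free probabilities, in $\Lambda_n$, that a bond at the origin is open. Define
$$\Delta=\Delta_0,\qquad \tau(n)=n^2\Delta(n),\qquad \xi(r)=\min\{n:\tau(n)\ge1/r\}.\tag{6}$$
Non-integer arguments of $\tau$ are rounded down, and $\xi(0)=\infty$. As recalled below, $\xi(|t|)$ is comparable to the correlation length, and
$$\tau(n)=n^{y_T+o(1)},\qquad y_T=3-\frac{3\pi}{2\arccos(-\sqrt Q/2)} .\tag{7}$$
Thus $y_T=6/5$ for $Q=3$ and $y_T=3/2$ for $Q=4$.

Throughout, $2<Q\le4$. Positive constants $c,C$ depend only on $Q$ unless stated otherwise, and $\asymp$ means equality up to such factors.

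**Theorem 1.** *On the $L\times L$ torus, $\mathcal Z(z)\ne0$ whenever*
$$|\mathrm{Re}\,z|\le1,\qquad|\mathrm{Im}\,z|\le c\max\{|\mathrm{Re}\,z|,\ 1/\tau(L)\}.\tag{8}$$

**Theorem 2.** *For any boundary condition, list the zeros $z_1,z_2,\dots$ by increasing modulus, with multiplicity. Then*
$$|z_j|\asymp\frac1{\tau(L/\sqrt j)}\qquad(1\le j\le cL^2).\tag{9}$$
*For $r\le1$, at most $CL/\xi(r)$ zeros satisfy both $|z|\le r$ and $|\mathrm{Im}\,z|\le c|\mathrm{Re}\,z|$.*

Hence all but $O(\sqrt j)$ of the first $j$ zeros lie in a fixed cone around the self-dual circle. On the torus all of them do. Together with (9), this shows that the width of the region (8) is optimal up to the constant.

**Corollary.** *(a) Every subsequential limit $\mu$ of $L^{-2}\sum_j\delta_{z_j}$ is supported, near $0$, in the cone $|\mathrm{Re}\,z|\le C|\mathrm{Im}\,z|$. For small $r$,*
$$\mu(|z|\le r)\asymp\xi(r)^{-2}=r^{2/y_T+o(1)}.\tag{10}$$
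*(b) The function $f(t)=\lim L^{-2}\log\mathcal Z(t)$ satisfies*
$$|f^{(k)}(t)|\le C^kk!\,|t|^{-k}\xi(|t|)^{-2}\qquad(k\ge2,\ 0<|t|\le1).\tag{11}$$

Equation (10) is the integrated form of (3), with $\kappa=2/3$ for $Q=3$ and $\kappa=1/3$ for $Q=4$.

### 2.1 Estimates on the real axis

We use the FKG inequality, the domain Markov property and monotonicity in boundary conditions [19]. We also use the following four results, with $t$ in a bounded interval.

**(A)** At $t=0$, the annulus $\Lambda_{2n}\setminus\Lambda_n$ contains an open circuit around $\Lambda_n$ with probability at least $c$, under any boundary condition on $\Lambda_{4n}$. The same holds for a dual circuit [1].

**(B)** We have $\tau(2n)\asymp\tau(n)$, and $\tau(n)/\tau(m)=(n/m)^{y_T+o(1)}$ as $n/m\to\infty$, uniformly in $m$. This follows from the quasi-multiplicativity of [13] and the scale-to-scale estimates of [14] for $Q=4$ and [15] for $Q<4$. The latter rests on the convergence of loops in [20].

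Since $1<y_T<2$, we can fix $1<a<y_T<b<2$ such that
$$c\,(n/m)^a\le\tau(n)/\tau(m)\le C\,(n/m)^b\qquad(m\le n).\tag{12}$$
In particular $\tau(\xi(r))\asymp1/r$ for bounded $r$, and
$$c\,(r'/r)^{1/b}\le\xi(r)/\xi(r')\le C\,(r'/r)^{1/a}\qquad(r\le r'\le1).\tag{13}$$

**(C)** By the stability theorem and scaling relations of [13], the correlation length is comparable to $\xi=\xi(|t|)$, and
$$\Delta_t(n)\le C\Delta(\min\{n,\xi\}),\qquad |p'(t)|\le C\sum_{n\le\xi}n\Delta(n)^2 .\tag{14}$$
Here $p(t)$ is the infinite-volume probability that a bond is open. It is continuous, and $p(0)=1/2$.

**(D)** For $t<0$, the wired measure on $\Lambda_{3n}$ connects $\Lambda_n$ to $\partial\Lambda_{2n}$ with probability at most $Ce^{-cn/\xi(|t|)}$. This is the coarse-graining estimate in the proof of [13, Theorem 1.3].

### 2.2 The energy of a cell

An *$\ell$-cell* is the set of bonds whose left or lower end lies in a rectangle of sites with sides between $\ell$ and $2\ell$. Bonds leaving the grid may be omitted. Put
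$$X_B=\sum_{e\in B}(\omega_e-\tfrac12),$$
and let $X$ be the same sum over all bonds. Then $\mathcal Z(t+w)$ is a nonzero multiple of $\phi_t(e^{wX})$.

**Lemma 1.** *For every $\lambda$ there is $C_\lambda$ such that, if $B$ is an $\ell$-cell and $t,s$ are real with $|t|,|s|\le\lambda/\tau(\ell)$, then*
$$\phi_t\bigl(e^{sX_B}\mid\text{bonds outside }B\bigr)\le C_\lambda .\tag{15}$$

*Proof.* By (12) with $a>1$, the sum in (14) is at most $C\xi^2\Delta(\xi)^2\asymp\Delta(\xi)/|t|$. For $0<v<|t|$, equations (12) and (13) give
$$\Delta(\xi(v))\le C(v/|t|)^{(2-b)/b}\Delta(\xi(|t|)).$$
Integrating $p'$, we obtain $|p(t)-\frac12|\le C\Delta(\xi(|t|))$.

Now give $B$ any boundary condition and a parameter $v$ with $|v|\le2\lambda/\tau(\ell)$. Then $\xi(|v|)\ge c_\lambda\ell$. Suppose the box of radius $d\ge1$ around a bond $e$ lies in $B$. Both $p(v)$ and the probability that $e$ is open lie between the free and wired values for that box. By (14) and (12), the latter probability therefore differs from $1/2$ by at most $C_\lambda\Delta(d)$.

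For each $d\ge0$, at most $C\ell$ bonds have $d$ as their largest admissible radius. Using $a>1$ again, the mean of $X_B$ is bounded in modulus by
$$C_\lambda\ell\Bigl(1+\sum_{d\le2\ell}\Delta(d)\Bigr)\le C_\lambda\tau(\ell).$$
The logarithm of the left side of (15) is the integral of this mean over $v$ from $t$ to $t+s$. ∎

Taking $s=\pm1/\tau(\ell)$ also bounds the conditional mean of $e^{|X_B|/\tau(\ell)}$.

This settles the critical window, for every boundary condition. Suppose $|t|\le\lambda/\tau(L)$, and regard the grid as a single cell. The extra bonds change $X$ by at most $2L\le C\tau(L)$. For $|w|\tau(L)\le1$, convexity gives
$$|\phi_t(e^{wX})-1|\le|w|\,\tau(L)\,\phi_t\bigl(e^{|X|/\tau(L)}\bigr).$$
Consequently
$$\mathcal Z(t+w)\ne0\qquad\text{if }|t|\le\lambda/\tau(L),\quad|w|\le c_\lambda/\tau(L).\tag{16}$$

### 2.3 Expansion at the correlation length

Fix $-1\le t<0$ and put $\ell=M\xi(|t|)$, where $M$ is a large integer. Suppose $L\ge10\ell$. Divide the bond set $\mathcal E$ of the torus into an $m\times m$ array of $\ell$-cells, with $m=\lfloor L/\ell\rfloor$. Two cells are adjacent if they share a side or a corner. For a set $A$ of cells, $A^+$ denotes $A$ together with the adjacent cells.

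For $\Gamma\subset\mathcal E$, let $\phi_\Gamma$ be the measure at parameter $t$ with all bonds outside $\Gamma$ closed. For complex $w$ with $|w|\le\eta/\tau(\ell)$, define
$$f_B=e^{wX_B}-1,\qquad f_T=\prod_{B\in T}f_B,\qquad F_S=\prod_{B\in S}(1+f_B),\qquad\Xi(\Gamma,S)=\phi_\Gamma(F_S).$$
Whenever we write $\Xi(\Gamma,S)$, the cells of $S$ are contained in $\Gamma$.

Call $B$ *bad* if $B^+$ contains an open path of diameter at least $\ell/2$. Given $\gamma>0$, we can choose first $M$ and then $\eta$ so that
$$\phi_\Gamma(\text{all cells of }D\text{ are bad})\le\gamma^{4|D|},\qquad\|f_T\|_4\le\gamma^{|T|}.\tag{17}$$
Here $D$ is any set of cells, $T$ is any set of cells contained in $\Gamma$, and norms refer to $\phi_\Gamma$.

For the first bound, cover $B^+$ by a bounded number of boxes of radius $\lfloor\ell/10\rfloor$ and apply (D). Given the bonds outside $B^{++}$, the cell $B$ is bad with probability at most $Ce^{-cM}$. At least $|D|/81$ cells of $D$ have pairwise disjoint sets $B^{++}$, so successive conditioning proves the bound.

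For the second bound, note that $|t|\le CM^b/\tau(\ell)$, so Lemma 1 applies. For $\eta\le1/4$, convexity gives $|f_B|^4\le(4\eta)^4e^{|X_B|/\tau(\ell)}$. Again we condition successively.

**Exploring clusters.** For a set $A$ of cells, take the clusters of all endpoints of bonds in $A$. Let $H(A)$ be the set of bonds with an endpoint in these clusters, and let $K(A)$ be the set of cells that meet $H(A)$. Every bond leaving these clusters is closed. Therefore:

> Given $H(A)$ and the states of its bonds, the remaining bonds have law $\phi_{\Gamma\setminus H(A)}$.

Also, every cell of $K(A)\setminus A^+$ is bad.

Fix $A$. Call a set $T$ of cells *attached* if it can be ordered as $B_1,B_2,\dots$ with $B_i\in K(A\cup\{B_1,\dots,B_{i-1}\})$. We abbreviate $H=H(A\cup T)$ and $K=K(A\cup T)$. Whether $T$ is attached is determined by the bonds of $H$.

Every set of cells has a unique largest attached subset $T$. It is characterized by the property that the remaining cells lie outside $K$. Expanding $F_S$ and grouping the terms by this subset gives
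$$F_S=\sum_{T\subset S}\mathbf 1_{\{T\text{ attached}\}}\,f_T\,F_{S\setminus K}.\tag{18}$$
If $g$ is determined by $H(A)$ and the states of its bonds, it follows that
$$\phi_\Gamma(gF_S)=\sum_{T\subset S}\phi_\Gamma\Bigl(g\,f_T\,\mathbf 1_{\{T\text{ attached}\}}\,\Xi(\Gamma\setminus H,S\setminus K)\Bigr).\tag{19}$$

To bound such sums, put $D=K\setminus(A\cup T)^+$ and $k=|T|+|D|$. Then $|K|\le9(|A|+k)$. If $T$ is attached, $K$ contains $A$ and each component of $K$ meets $A$. There are at most $2^{8n}$ such sets with $n$ cells, since each is specified by at most $8n$ yes-or-no tests of neighbouring cells. Each has $2^n$ subsets $T$, and $(K,T)$ determines $D$.

By Hölder's inequality and (17),
$$\phi_\Gamma\bigl(|g|\,|f_T|\,\mathbf 1_{\{D\text{ bad}\}}\bigr)\le\|g\|_2\,\gamma^k .$$
Hence there is an absolute constant $C_0\ge1$ such that, for $C_0\gamma\le1/2$ and $k_0\ge0$,
$$\sum_{T\subset S,\ |T|\ge k_0}\phi_\Gamma\Bigl(|g|\,|f_T|\,\mathbf 1_{\{T\text{ attached}\}}\,3^{|K|}\Bigr)\le\|g\|_2\sum_{k\ge k_0}C_0^{|A|+k}\gamma^k\le2C_0^{|A|}(C_0\gamma)^{k_0}\|g\|_2 .\tag{20}$$
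We now fix $\gamma=1/(8C_0^2)$, and with it $M$ and $\eta$.

**Lemma 2.** *For all $\Gamma$ and $S$, we have $\Xi(\Gamma,S)\ne0$, and:*

1. *If $B\in S$, then $|\Xi(\Gamma,S)/\Xi(\Gamma,S\setminus\{B\})-1|\le1/2$.*
2. *If $\Gamma'\subset\Gamma$ and $\Gamma\setminus\Gamma'$ lies in one cell $B\notin S$, then $|\Xi(\Gamma',S)/\Xi(\Gamma,S)-1|\le1/2$.*
3. *If $g$ is as in (19), then $|\phi_\Gamma(gF_S)|\le2C_0^{|A|}\|g\|_2\,|\Xi(\Gamma,S)|$.*

*Proof.* We prove 1 and 2 by induction on $|S|$, for all $\Gamma$ simultaneously. The case $S=\emptyset$ is trivial.

Suppose 1 is known for $S$ and its subsets, and 2 is known for $S\setminus K$. Restore the bonds of $H$ one cell at a time, and then restore the cells of $S\cap K$. This gives
$$|\Xi(\Gamma\setminus H,S\setminus K)|\le(3/2)^{|K|}\,2^{|K|}\,|\Xi(\Gamma,S)|=3^{|K|}|\Xi(\Gamma,S)| .\tag{21}$$
By (19) and (20), statement 3 holds for $S$ as soon as 1 and 2 hold for sets of size at most $|S|$.

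*Statement 1.* Put $S'=S\setminus\{B\}$. Then $\Xi(\Gamma,S)-\Xi(\Gamma,S')=\phi_\Gamma(f_BF_{S'})$. Apply 3 to $S'$ with $A=\{B\}$ and $g=f_B$. The difference is at most $2C_0\gamma|\Xi(\Gamma,S')|\le\frac12|\Xi(\Gamma,S')|$.

*Statement 2.* Take $A=\{B\}$, and couple $\omega\sim\phi_\Gamma$ with $\omega'\sim\phi_{\Gamma'}$ as follows. Reveal the bonds of $B$, and then explore $H(A)$ in $\omega$ one bond at a time. Use the same uniform random variable for each bond in both configurations. Monotonicity keeps $\omega'\le\omega$.

When the exploration ends, the bonds leaving the explored clusters are closed in both configurations. Both conditional laws are therefore $\phi_{\Gamma\setminus H(A)}$, and we complete the two configurations identically.

Equation (18) is an algebraic identity in the numbers $f_B$. We may thus apply it to both $F_S(\omega)$ and $F_S(\omega')$, computing attachment, $H$ and $K$ from $\omega$ in both cases. Subtracting and conditioning gives
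$$\Xi(\Gamma,S)-\Xi(\Gamma',S)=\sum_{T\subset S}\mathbb E\Bigl[\bigl(f_T(\omega)-f_T(\omega')\bigr)\mathbf 1_{\{T\text{ attached}\}}\,\Xi(\Gamma\setminus H,S\setminus K)\Bigr].$$
The term $T=\emptyset$ vanishes. In every other term $S\setminus K$ is smaller than $S$, so (21) is available.

The moment bound in (17) holds for both $f_T(\omega)$ and $f_T(\omega')$. Hence (20), with $g=1$ and $k_0=1$, applies to each part. The difference is at most $4C_0^2\gamma|\Xi(\Gamma,S)|=\frac12|\Xi(\Gamma,S)|$. ∎

### 2.4 The zero-free sector

*Proof of Theorem 1.* Let $t=\mathrm{Re}\,z$ and $\ell=M\xi(|t|)$. If $L<10\ell$, then $|t|\le C/\tau(L)$, and (16) proves the claim.

Otherwise $\eta/\tau(\ell)\ge c\max\{|t|,1/\tau(L)\}$. It therefore suffices to show that $\mathcal Z(t+w)\ne0$ for $|w|\le\eta/\tau(\ell)$. For $t<0$ this is Lemma 2, with $\Gamma=\mathcal E$ and $S$ the set of all cells.

For $t>0$ we use duality. Let $\rho(\omega)\in\{0,1,2\}$ be the rank of the subgroup of the homology of the torus generated by the open cycles. If $\omega^*$ is the dual configuration, Euler's formula gives
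$$k(\omega)=L^2-|\omega|+k(\omega^*)+1-\rho(\omega^*).$$
Therefore
$$\mathcal Z(z)=Q\,e^{2zL^2}\sum_\omega(\sqrt Q\,e^{-z})^{|\omega|}Q^{k(\omega)-\rho(\omega)} .\tag{22}$$
It remains to show that $\phi_{-t}\bigl((1+g)e^{-wX}\bigr)\ne0$, where $g=Q^{-\rho}-1$.

Let $A_0$ be the row and column of cells containing the *seam*, that is, the bonds that close the grid into a torus. Every noncontractible cycle meets the seam, so $g$ is determined by $H(A_0)$. Moreover $|g|\le\mathbf 1_{\{\rho\ge1\}}$.

A noncontractible open cycle produces a connected set of $m$ bad cells. By (17),
$$\|g\|_2^2\le m^2\,2^{8m}\gamma^{4m}.$$
Since $|A_0|\le2m$, statement 3 of Lemma 2 yields
$$|\phi_{-t}(g\,e^{-wX})|\le2m(4C_0\gamma)^{2m}\,|\phi_{-t}(e^{-wX})|\le\tfrac12|\phi_{-t}(e^{-wX})| .$$
As $\phi_{-t}(e^{-wX})\ne0$, the theorem follows. ∎

*Proof of the last assertion of Theorem 2.* Let $G$ be the grid with an arbitrary boundary condition. Take $-1\le t<0$ with $L\ge10\ell$. Put $A=A_0^+$, and let $S$ consist of all other cells. Write $e^{wX}=gF_S$, where $g$ contains the bonds of $A$ and the extra bonds. Lemma 1 and the inequality $\tau(\ell)\ge c\ell$ give $\|g\|_2\le e^{Cm}$.

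Regard the seam as closed, and reveal the extra bonds together with $H(A\cup T)$. All clusters of boundary sites have then been explored, so the remaining bonds have the torus law $\phi_{\mathcal E\setminus H}$. The bounds (17) remain valid on $G$ for $T\subset S$ and for $D$ disjoint from $A^+$, because their proofs allow arbitrary exterior configurations. Thus (19)–(21) apply and give
$$|\phi_{G,t}(e^{wX})|\le e^{Cm}\,|\Xi(\mathcal E,S)|\qquad(|w|\le\eta/\tau(\ell)).\tag{23}$$

The ratio $\phi_{G,t}(e^{wX})/\Xi(\mathcal E,S)$ is analytic in this disc and equals $1$ at $w=0$. By Jensen's formula, it has at most $Cm$ zeros in the disc of half the radius.

For $t>0$, explore dual clusters instead, using the duals of the cells. The explored faces form a connected set containing the outer face of the grid. Each unexplored region is enclosed by an open circuit and carries the wired measure. Its dual therefore carries the free measure at parameter $-t$. The same argument gives (23), with $\Xi$ evaluated at $(-t,-w)$.

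We conclude that the disc $|z-t|\le c|t|$ contains at most $CL/\xi(|t|)$ zeros. If $L<10\ell$, it contains none, by (16). Cover a sufficiently narrow double sector of radius $r$ by such discs, with centres in geometric progression. By (13), their contributions sum to at most $CL/\xi(r)$. ∎

### 2.5 Counting the zeros

*Proof of (9).* Let $\Phi(z)=\phi_0(e^{zX})$. Let $N(r)$ count its zeros in $|z|\le r$, and put $V(r)=(L/\xi(r))^2$.

**Upper bound.** For $r\le1$, divide the grid into $\ell$-cells with $\ell=\min\{\xi(r),L\}$. Lemma 1 and successive conditioning give
$$\log\Phi(\pm2r)\le C(L/\ell)^2 .$$
The extra bonds contribute at most $4Lr\le CL/\ell$, which is included in this bound.

We have $|\Phi(z)|\le\Phi(\mathrm{Re}\,z)$, and $\Phi$ is convex on the real axis. Jensen's formula therefore gives $N(r)\le C\max\{1,V(r)\}$. By (16), $N(r)=0$ unless $r\ge c/\tau(L)$, in which case $V(r)\ge c$. For $r\ge1$ we use $|X|\le CL^2$ instead. Altogether,
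$$N(r)\le CV(r)\quad(r\le1),\qquad N(r)\le CL^2r\quad(r\ge1).\tag{24}$$

**Lower bound.** Let $r\le1$ and $n=\xi(r)\le L/20$. The interior of the grid contains at least $cV(r)$ disjoint translates of $\Lambda_{4n}$. In one of them, let $Y$ be the number of open bonds in the central $\Lambda_n$.

Condition on an open circuit in $\Lambda_{2n}\setminus\Lambda_n$. The law in $\Lambda_n$ then dominates the wired measure of $\Lambda_{2n}$. Given a dual circuit, it is instead dominated by the free measure. The two conditional means of $Y$ consequently differ by at least $cn^2\Delta(3n)\ge c\tau(n)$. Both events have probability at least $c$ by (A), so
$$\mathrm{Var}\,Y\ge c\tau(n)^2\ge c/r^2 .$$

If $Y'$ is an independent copy of $Y$, then
$$\phi_0(e^{rY})\,\phi_0(e^{-rY})=\mathbb E\cosh r(Y-Y')\ge1+r^2\,\mathrm{Var}\,Y .$$
By the FKG inequality, each of $\Phi(r)$ and $\Phi(-r)$ is at least the product of the corresponding factors for the boxes and for the remaining bonds. The two factors for the remaining bonds have product at least $1$. Hence
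$$\log\bigl(\Phi(r)\Phi(-r)\bigr)\ge cV(r).\tag{25}$$

Since $\Phi$ is entire of exponential type, Hadamard's theorem gives $\Phi(r)\Phi(-r)=\prod_j(1-r^2/z_j^2)$. Thus
$$cV(r)\le\sum_j\log\Bigl(1+\frac{r^2}{|z_j|^2}\Bigr)=\int_0^\infty\frac{2r^2N(s)}{s(s^2+r^2)}\,ds .\tag{26}$$
By (13) and (24),
$$N(s)\le C(s/r)^{2/b}V(r)\quad(s\le r),\qquad N(s)\le C(s/r)^{2/a}V(r)\quad(s\ge r).$$
The ranges $s<\epsilon r$ and $s>r/\epsilon$ therefore contribute at most $C(\epsilon^{2/b}+\epsilon^{2-2/a})V(r)$ to (26). For a small fixed $\epsilon$, this is less than half the left side. The middle range contributes at most $4N(r/\epsilon)\log(1/\epsilon)$. We obtain
$$N(Cr)\ge cV(r).\tag{27}$$

Take $r=1/\tau(c'L/\sqrt j)$ with $c'$ small. For $j\le cL^2$ this choice is admissible, and (27) gives $N(Cr)\ge j$. By (12), $|z_j|\le C/\tau(L/\sqrt j)$, which is at most $1$ when $c$ is small.

Conversely, $j\le N(|z_j|)\le CV(|z_j|)$ gives $\xi(|z_j|)\le CL/\sqrt j$. By (12), this implies $|z_j|\ge c/\tau(L/\sqrt j)$. ∎

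*Proof of the Corollary.* The double sector contains $O(L)$ zeros, so its interior has no mass in the limit. Equation (10) follows from (24), (27) and (13).

For (b), let $t<0$ and work on the torus. By statement 1 of Lemma 2, $\phi_t(e^{wX})$ is a product of $m^2$ analytic factors, each within $1/2$ of $1$. Hence
$$L^{-2}\,|\log\phi_t(e^{wX})|\le C\xi(|t|)^{-2}\qquad(|w|\le c|t|).$$
For real $w$, the function $L^{-2}\log\phi_t(e^{wX})$ converges to $f(t+w)-f(t)-w$. Vitali's theorem extends the convergence to the disc, and Cauchy's inequalities give (11). The case $t>0$ follows from $f(t)=f(-t)+2t$, a consequence of (22). ∎

## 3 Conclusions

For $2<Q\le4$, the Fisher zeros approach the critical point transversally. Their distances obey finite-size scaling up to constant factors, from the first zero to a positive fraction of all zeros. For the three-state model, the number of zeros per site within distance $r$ of the critical point is $r^{5/3+o(1)}$ in the thermodynamic limit. This establishes, in integrated form, the scaling law for the density examined numerically in [7]. Any logarithmic corrections at $Q=4$ are carried by the function $\tau$.

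The argument does not determine the opening angle of the sector. It therefore does not prove the circle conjecture of [8], nor the existence of a pointwise density $g(\theta)$. It also requires $y_T>1$, through Lemma 1 and (26), so a different method would be needed for $1<Q<2$.
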